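\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\,\,(\mathrm{mod}\,\,#1)}
\newcommand{\bfalp}{{\boldsymbol\alpha}}
\newcommand{\bfbet}{{\boldsymbol\beta}}
\newcommand{\grf}{{\mathfrak f}}
\newcommand{\grB}{{\mathfrak B}}
\newcommand{\dbR}{{\mathbb R}}
\newcommand{\dbZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dal}{\,\mathrm{d}\bfalp}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Vinogradov's mean value theorem]{Vinogradov's mean value theorem\\
via quotients of square functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short and self-contained proof of the main conjecture in
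Vinogradov's mean value theorem. In particular, we recover Wooley's optimal
estimate for the moments of order $2s$ with $s\ge k^2-1$, as well as his
estimates for smaller $s$. There is no induction on the degree and no
iteration of mixed mean values. Parseval's identity modulo a fixed prime,
H\"older's inequality and the pigeonhole principle lead directly to one linear
recurrence for Vinogradov's integral.
\end{abstract}
\maketitle

\section{Introduction}
Much of what is known about exponential sums of large degree depends on
Vinogradov's mean value theorem. The optimal exponents in this theorem have
been known for a decade, thanks to efficient congruencing and to decoupling.
Both methods reach them by passing repeatedly through a family of auxiliary
mean values, and controlling this iteration is a large part of the work. The
purpose of this paper is to show that the iteration can be dispensed with. The
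resulting proof occupies about three pages and quotes no earlier result on
exponential sums.

Write $e(z)=e^{2\pi iz}$ and $\psi(x;\bfalp)=\alpha_1x+\ldots+\alpha_kx^k$,
and let $\oint$ denote integration over $(\dbR/\dbZ)^k$. For $X\ge 1$,
Vinogradov's integral is
\[
J_{s,k}(X)=\oint\Bigl|\sum_{1\le x\le X}e(\psi(x;\bfalp))\Bigr|^{2s}\dal .
\]
It is equal to the number of solutions of
\begin{equation}\label{1.1}
x_1^j+\ldots+x_s^j=y_1^j+\ldots+y_s^j\quad(1\le j\le k)
\end{equation}
in positive integers not exceeding $X$. Constants implied by $\ll$ may depend
on $s$, $k$ and $\eps$. In \S5 we finish the proof of the following estimate,
traditionally called the main conjecture.

\begin{theorem}\label{theorem1.1}
Let $s\ge 1$ and $k\ge 2$ be integers, and let $\eps>0$. Then
\[
J_{s,k}(X)\ll X^\eps\bigl(X^s+X^{2s-\frac12k(k+1)}\bigr).
\]
\end{theorem}

Since $k^2-1\ge\frac12k(k+1)$, this contains the principal theorem of Wooley's
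second paper on efficient congruencing \cite[Theorem 1.1]{Woo2013}.

\begin{corollary}\label{corollary1.2}
If $k\ge 3$, $s\ge k^2-1$ and $\eps>0$, then
$J_{s,k}(X)\ll X^{2s-\frac12k(k+1)+\eps}$.
\end{corollary}

The other bounds for $J_{s,k}(X)$ in \cite{Woo2013} follow too, as we check in
\S6. Wooley had earlier obtained Corollary \ref{corollary1.2} in the range
$s\ge k(k+1)$ (see \cite{Woo2012}). Theorem \ref{theorem1.1} is classical for
$k=2$. It is due to Wooley \cite{Woo2016} for $k=3$, with a simplified
treatment by Heath-Brown \cite{HB2022}, and to Bourgain, Demeter and Guth
\cite{BDG2016} for $k\ge 4$. Wooley \cite{Woo2019} subsequently treated all
degrees by nested efficient congruencing, and this inspired the proof of Guo,
Li, Yung and Zorin-Kranich \cite{GLYZ2021}, the simplest previously known to
us.

The last two proofs proceed by induction on $k$, and need the estimates of
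lower degree for perturbations of the moment curve. These are used to relate
about $k$ asymmetric bilinear quantities, each depending on two scales, and a
bootstrapping argument then shows that an extremal exponent vanishes. The
proof in \cite{Woo2013} avoids induction on $k$, but it counts solutions of
auxiliary congruences and follows two kinds of mixed mean value through a long
iteration. None of these steps is needed here. It should be said that
\cite{BDG2016} and \cite{GLYZ2021} also prove a decoupling inequality over
$\dbR$, which we do not address.

As our argument is direct, it gives explicit constants at no extra cost. For
explicit bounds with larger $s$, see Steiner \cite{Ste2016}.

\begin{theorem}\label{theorem1.3}
Let $k\ge 2$ and $s=\frac12k(k+1)$. For every natural number $N$ and every
$X\ge 1$, we have
\[
J_{s,k}(X)\le(2k)^{30sN^2k^N}X^{s+2s/N}.
\]
\end{theorem}

The method is quickly described. Take $s=1+2+\ldots+k$ and fix a prime $p$.
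Split the exponential sum into residue classes modulo $p^c$, and let
$S_c(\bfalp)$ be the sum of the squared moduli of the pieces, so that
$J_{s,k}(X)=\oint S_0^s\dal$. We would like to replace $S_0$ by $S_b$ for some
$b\ge 1$, and to this end we consider the quotient
\begin{equation}\label{1.2}
R_b=\frac{S_0}{S_b}\cdot\frac{S_0}{S_{2b}}\cdots\frac{S_0}{S_{kb}}.
\end{equation}
Two observations suffice. First, outside a set that is easily handled, $R_b$
is bounded on average against any power of the modulus of a single piece
modulo $p^b$. Second, for almost every $\bfalp$ there is a bounded value of
$b$ for which $(S_0/S_b)^s$ is not much larger than $1+R_b$. To see why the
second is plausible, note that if $S_0/S_c$ were exactly $p^{tc}$ for all $c$,
then we would have $R_b=(S_0/S_b)^{1+2+\ldots+k}$.

Several ingredients are borrowed. The use of residue classes modulo prime
powers goes back to Linnik \cite{Lin1943} and Karatsuba \cite{Kar1973}. That
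variables confined to one class modulo $p^b$ impose conditions modulo
$p^b,p^{2b},\ldots,p^{kb}$ on the others is the basis of \cite{Woo2012,
Woo2013}. Wooley's multigrade method \cite{Woo2015} exploits such moduli in
succession, and is the nearest relative of our Lemma \ref{lemma3.2}. The
dichotomy in \S4 is that of Bourgain and Guth \cite{BG2011}. Square functions
at different scales are compared pointwise, and averaged into one another, in
the high-low method of Guth, Maldague and Wang \cite{GMW2024} and in its
$p$-adic forms \cite{GLY2023, DFGGL2026, LY2026}; for $k=2$ these give much
more precise bounds than ours. Pigeonholing over scales is also a familiar
device. What we believe to be new is the use of the square functions as
denominators in \eqref{1.2}, together with the choice of $b$ as a function of
$\bfalp$.

Notation is fixed in \S2. The first observation is proved in \S\S3 and 4. In
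\S5 we prove the second, and deduce Theorems \ref{theorem1.1} and
\ref{theorem1.3}. Some complements, including a version with arbitrary
coefficients, are collected in \S6.

\section{Preliminaries and notation}
In \S\S2--5 we fix $k\ge 2$ and a prime $p>(2k)^4$, and we put
\[
s=\tfrac12k(k+1)\quad\text{and}\quad J(X)=J_{s,k}(X).
\]
Note that $s\ge k+1\ge 3$. Until the end of \S5 we take $X=p^H$, with $H$ a
non-negative integer. For integers $c\ge 0$ and $\zeta$, put
\[
\grf_c(\bfalp;\zeta)=\sum_{\substack{1\le x\le X\\ x\equiv\zeta\mmod{p^c}}}
e(\psi(x;\bfalp)).
\]
The argument $\bfalp$ will usually be omitted. Our square functions are
\[
S_c=\sum_{1\le\zeta\le p^c}|\grf_c(\zeta)|^2\quad(c\ge 0)
\qquad\text{and}\qquad
S_c(\xi)=\sum_{\substack{1\le\zeta\le p^c\\ \zeta\equiv\xi\mmod p}}
|\grf_c(\zeta)|^2\quad(c\ge 1).
\]
Thus $J(X)=\oint S_0^s\dal$, while $S_1(\xi)=|\grf_1(\xi)|^2$ and
$S_c(\xi)\le S_c$. Cauchy's inequality gives
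\begin{equation}\label{2.1}
S_0\le p^cS_c.
\end{equation}
Each $S_c$ is a trigonometric polynomial with integral $X$, and so vanishes
only on a set of measure zero. In particular, the quotients $R_b$ of
\eqref{1.2} are defined almost everywhere.

We need the usual consequence of translation-dilation invariance.

\begin{lemma}\label{lemma2.1}
If $0\le c\le H$ and $1\le\zeta\le p^c$, then
$\oint|\grf_c(\zeta)|^{2s}\dal=J(X/p^c)$.
\end{lemma}

\begin{proof}
The integral counts the solutions of \eqref{1.1} in which every variable has
the form $\zeta+p^c(z-1)$ with $1\le z\le X/p^c$. Now \eqref{1.1} says that
$\sum P(x_i)=\sum P(y_i)$ for all real polynomials $P$ of degree at most $k$.
This condition is unaffected when the same invertible affine substitution is
made in all the variables.
\end{proof}

\section{The averaging step}
Translating $\bfalp$ adds a polynomial to the phase $\psi(x;\bfalp)$. Our
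first lemma describes the effect on the square functions when this polynomial
has denominator $p^{m+1}$.

\begin{lemma}\label{lemma3.1}
Let $m\ge 1$, let $P\in\dbZ[t]$ have degree at most $k$, and define
$\bfbet\in\dbR^k$ by $\psi(t;\bfbet)=(P(t)-P(0))/p^{m+1}$. Call a function on
$(\dbR/\dbZ)^k$ invariant if it is unchanged by the translation
$\bfalp\mapsto\bfalp+\bfbet$.
\begin{enumerate}
\item[(i)] If $P$ is constant modulo $p^{m+1}$ on the class $\zeta$ modulo
$p^c$, then $|\grf_c(\zeta)|$ is invariant. In particular, $S_c$ and
$S_c(\xi)$ are invariant whenever $c\ge m+1$.
\item[(ii)] If $p\mid P'(\xi)$, then $S_m(\xi)$ is invariant.
\item[(iii)] If $p\nmid P'(\xi)$, and $W\ge 0$ is measurable and invariant,
then
\[
\oint WS_m(\xi)\dal=\oint WS_{m+1}(\xi)\dal .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), the translation multiplies every term of $\grf_c(\zeta)$ by the
same number of modulus $1$. Next, since $2m\ge m+1$, for $\zeta\equiv\xi\mmod p$
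and $y\in\dbZ$ we have
\begin{equation}\label{3.1}
P(\zeta+p^my)\equiv P(\zeta)+p^myP'(\xi)\mmod{p^{m+1}}.
\end{equation}
Hence (ii) follows from (i). For the same $\zeta$ and any integer $h$, the
congruence \eqref{3.1} also gives
\[
|\grf_m(\bfalp+h\bfbet;\zeta)|
=\Bigl|\sum_{y=0}^{p-1}e(hyP'(\xi)/p)\,\grf_{m+1}(\bfalp;\zeta+p^my)\Bigr|.
\]
When $p\nmid P'(\xi)$, Parseval's identity modulo $p$ therefore shows that
\[
\frac1p\sum_{h=1}^p|\grf_m(\bfalp+h\bfbet;\zeta)|^2
=\sum_{y=0}^{p-1}|\grf_{m+1}(\bfalp;\zeta+p^my)|^2.
\]
Summing over $\zeta$, we see that $S_{m+1}(\xi)$ is the average of the
translates of $S_m(\xi)$ by $h\bfbet$ $(1\le h\le p)$. As $W$ is invariant,
each translate has the same integral against $W$ as $S_m(\xi)$ itself. This
proves (iii).
\end{proof}

The next estimate is the heart of the proof. The idea is to distribute the
$k-1$ zeros of $P'$ so that all factors of the integrand but one are
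invariant.

\begin{lemma}\label{lemma3.2}
Let $b\ge 1$, and let $\xi_1,\ldots,\xi_k,\eta$ be pairwise incongruent modulo
$p$. Then
\[
\oint|\grf_b(\eta)|^{2s}\prod_{j=1}^k\frac{S_1(\xi_j)}{S_{jb}}\dal
\le\oint|\grf_b(\eta)|^{2s}\dal .
\]
\end{lemma}

\begin{proof}
For $1\le m\le kb+1$, put
\[
I_m=\oint|\grf_b(\eta)|^{2s}\prod_{\substack{1\le j\le k\\ jb\ge m}}
\frac{S_m(\xi_j)}{S_{jb}}\dal .
\]
The lemma asserts that $I_1\le I_{kb+1}$, so it suffices to show that
$I_m\le I_{m+1}$ for $1\le m\le kb$. Let $l$ be the least integer with
$lb\ge m+1$. If the product has a factor with $jb=m$, then that factor is
$S_m(\xi_j)/S_m\le 1$, and we discard it. Thus
\begin{equation}\label{3.2}
I_m\le\oint|\grf_b(\eta)|^{2s}\prod_{l\le j\le k}
\frac{S_m(\xi_j)}{S_{jb}}\dal .
\end{equation}
We claim that for $i=l,\ldots,k$ in turn, the numerator $S_m(\xi_i)$ may be
replaced by $S_{m+1}(\xi_i)$ without changing the last integral. These
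replacements turn it into $I_{m+1}$, as required.

To make the replacement with index $i$, we apply Lemma \ref{lemma3.1} to
\[
P(t)=k!\int_\eta^t(u-\eta)^{l-1}\prod_{\substack{l\le j\le k\\ j\ne i}}
(u-\xi_j)\,\mathrm{d}u .
\]
The integrand has degree $(l-1)+(k-l)=k-1$. On expanding it in powers of
$u-\eta$, we see that $P$ has degree $k$ and lies in $(t-\eta)^l\dbZ[t]$. So
$p^{lb}\mid P(x)$ whenever $x\equiv\eta\mmod{p^b}$, and since $lb\ge m+1$, part
(i) shows that $|\grf_b(\eta)|$ is invariant. The denominators $S_{jb}$ in
\eqref{3.2}, and the numerators $S_{m+1}(\xi_j)$ with $l\le j<i$, are also
invariant by (i). The numerators $S_m(\xi_j)$ with $i<j\le k$ are invariant by
(ii), because $P'(\xi_j)=0$. Finally, we have $p\nmid P'(\xi_i)$, because $p>k$
and $\xi_i$ is incongruent to $\eta$ and to the other $\xi_j$. The claim now
follows from (iii), with $W$ the product of all factors other than
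$S_m(\xi_i)$.
\end{proof}

\section{The conditioning process}
To apply Lemma \ref{lemma3.2} to $R_b$, we must bound $S_0^k$ in terms of sums
over distinct classes modulo $p$. Write $f=\grf_0(0)$ for the full exponential
sum, so that $S_0=|f|^2$. Call a class $\xi$ modulo $p$ \emph{large} at
$\bfalp$ if $|\grf_1(\xi)|\ge|f|/(2p)$, and let $\grB$ be the set of $\bfalp$
at which more than $k$ classes are large.

\begin{lemma}\label{lemma4.1}
Outside $\grB$ we have
\begin{equation}\label{4.1}
S_0^s\le(2k)^{2s}\sum_{\xi=1}^p|\grf_1(\xi)|^{2s}.
\end{equation}
Moreover, for all integers $b\ge 1$ and $\eta$, we have
\begin{equation}\label{4.2}
\int_\grB|\grf_b(\eta)|^{2s}(1+R_b)\dal\le p^{4k}\oint|\grf_b(\eta)|^{2s}\dal .
\end{equation}
\end{lemma}

\begin{proof}
The classes that are not large contribute at most $|f|/2$ in modulus to
$f=\sum_\xi\grf_1(\xi)$. Outside $\grB$ at most $k$ classes remain, so that
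$|f|\le 2k\max_\xi|\grf_1(\xi)|$. This gives \eqref{4.1}.

At each point of $\grB$ there are at least $k$ large classes other than that
of $\eta$. On $\grB$ we therefore have
\[
R_b\le(2p)^{2k}\sum_{\xi_1,\ldots,\xi_k}\,\prod_{j=1}^k
\frac{S_1(\xi_j)}{S_{jb}},
\]
where the sum is over all $k$-tuples of classes modulo $p$ that are distinct
from one another and from that of $\eta$. There are at most $p^k$ such tuples.
Lemma \ref{lemma3.2} thus yields \eqref{4.2} with the constant
$1+(4p^3)^k\le p^{4k}$.
\end{proof}

\section{The inductive process}
Fix a natural number $N$, and put
\[
A=4N^2\quad\text{and}\quad B=Ak^N.
\]
We first choose a scale $b$ between $A$ and $B$ that is adapted to the point
$\bfalp$. This is where the value of $s$ matters.

\begin{lemma}\label{lemma5.1}
For almost every $\bfalp$ there is an integer $b$, with $A\le b\le B$, such
that
\begin{equation}\label{5.1}
S_0^s\le p^{sb/N}S_b^s(1+R_b).
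\end{equation}
\end{lemma}

\begin{proof}
We may assume that $S_c>0$ for all $c\ge 0$. For $c\ge 1$ define $t(c)$ by
$S_0/S_c=p^{ct(c)}$, so that $t(c)\le 1$ by \eqref{2.1}. Suppose that
\eqref{5.1} fails for every integer $b$ in $[A,B]$. For each such $b$, on using
$1+R_b\ge\max\{1,R_b\}$ and comparing exponents of $p$, we find that
\[
t(b)>0\quad\text{and}\quad s\,t(b)>\frac sN+\sum_{j=1}^kj\,t(jb).
\]
Since $s=1+2+\ldots+k$, it follows that $t(jb)<t(b)-1/N$ for some $j$ with
$1\le j\le k$. Start with $b=A$, and pass from $b$ to $jb$ in this way $N$
times. We never leave $[A,B]$, and we arrive at a value of $b$ with
$t(b)<t(A)-1\le 0$. This is a contradiction.
\end{proof}

Combining the last two lemmata, we obtain the recurrence.

\begin{lemma}\label{lemma5.2}
If $X=p^H$ with $H\ge B$, then
\[
J(X)\le(2k)^{2s}pJ(X/p)+p^{4k}\sum_{b=A}^Bp^{sb+sb/N}J(X/p^b).
\]
\end{lemma}

\begin{proof}
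By \eqref{4.1} and Lemma \ref{lemma2.1}, the first term bounds the integral of
$S_0^s$ over the complement of $\grB$. H\"older's inequality gives
$S_b^s\le p^{(s-1)b}\sum_{\eta=1}^{p^b}|\grf_b(\eta)|^{2s}$, and so Lemma
\ref{lemma5.1} shows that
\[
\int_\grB S_0^s\dal\le\sum_{b=A}^Bp^{(s-1)b+sb/N}\sum_{\eta=1}^{p^b}
\int_\grB|\grf_b(\eta)|^{2s}(1+R_b)\dal .
\]
By \eqref{4.2} and Lemma \ref{lemma2.1}, each integral on the right is at most
$p^{4k}J(X/p^b)$.
\end{proof}

\begin{lemma}\label{lemma5.3}
Put $\lambda=s+2s/N$. Then $J(p^H)\le p^{sB+\lambda H}$ for every integer
$H\ge 0$.
\end{lemma}

\begin{proof}
For $H<B$ this follows from the trivial bound $J(p^H)\le p^{2sH}$. For
$H\ge B$ we argue by induction on $H$. Lemma \ref{lemma5.2} and the inductive
hypothesis give
\[
\frac{J(p^H)}{p^{sB+\lambda H}}\le(2k)^{2s}p^{1-\lambda}
+p^{4k}\sum_{b\ge A}p^{-sb/N}.
\]
Since $p>(2k)^4$ and $\lambda\ge s\ge 3$, the first term is at most
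$p^{1-s/2}\le\frac12$. In the second we group the values of $b$ into blocks of
length $N$. As $A=4N^2$ and $s\ge k+1$, we obtain
\begin{equation}\label{5.2}
p^{4k}\sum_{b\ge A}p^{-sb/N}\le 2Np^{4k-4sN}\le 2Np^{-4N}\le\tfrac12 .
\end{equation}
The induction is complete.
\end{proof}

Theorem \ref{theorem1.3} now follows. Given any real $X\ge 1$, choose $H$ with
$X\le p^H\le pX$. Then
\[
J(X)\le J(p^H)\le p^{sB+\lambda}X^\lambda .
\]
Here $sB+\lambda\le s(4N^2k^N+3)\le 6sN^2k^N$, and Bertrand's postulate allows
us to take $p<(2k)^5$.

On taking $N\ge 2s/\eps$, we deduce that $J(X)\ll X^{s+\eps}$. For any other
moment, H\"older's inequality and the trivial bound for the exponential sum
give, respectively,
\[
J_{u,k}(X)\le J(X)^{u/s}\quad(u\le s)\qquad\text{and}\qquad
J_{u,k}(X)\le X^{2u-2s}J(X)\quad(u\ge s).
\]
This proves Theorem \ref{theorem1.1}, and with it Corollary
\ref{corollary1.2}.

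\section{Further consequences}
We first confirm that the remaining estimates of \cite{Woo2013} for
$J_{s,k}(X)$ are contained in Theorem \ref{theorem1.1}. Let $k\ge 3$, and let
$s$ again be an arbitrary natural number. Theorem 1.2 of that paper states that
$J_{s,k}(X)\ll X^{s+(r-1)/(k-r)+\eps}$ when
$1\le r\le\min\{k-2,\frac12k+1\}$ and $s\le r(k-r+2)$. In this range
$s\le\lfloor\frac14(k+2)^2\rfloor\le\frac12k(k+1)$, so Theorem
\ref{theorem1.1} gives the bound $X^{s+\eps}$. Theorem 1.4 of that paper states
that for integers $t$ with $1\le t\le k-1$, and $s\ge(k-t)(k+1)$, we have
\[
J_{s,k}(X)\ll X^{2s-\frac12k(k+1)+\Delta+\eps},\quad\text{where}\quad
\Delta=\frac{t(t-1)(k+1)}{2(k-1)}.
\]
This also follows from Theorem \ref{theorem1.1}, because $\Delta\ge 0$ and
\[
s-\tfrac12k(k+1)+\Delta\ge\frac{(k+1)(k-t)(k-t-1)}{2(k-1)}\ge 0.
\]

Finally, the brevity of our proof does not depend on the coefficients of the
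exponential sum being equal to $1$. It also yields the weighted estimate
obtained in \cite{BDG2016, Woo2019, GLYZ2021}.

\begin{theorem}\label{theorem6.1}
Let $k\ge 2$, $s=\frac12k(k+1)$ and $\eps>0$. For all complex numbers $a_x$, we
have
\[
\oint\Bigl|\sum_{1\le x\le X}a_xe(\psi(x;\bfalp))\Bigr|^{2s}\dal
\ll X^\eps\Bigl(\sum_{1\le x\le X}|a_x|^2\Bigr)^s.
\]
\end{theorem}

\begin{proof}
Let $D(X)$ be the supremum of the left hand side subject to $\sum|a_x|^2=1$.
Then $D$ is non-decreasing, and $D(X)\le X^s$ by Cauchy's inequality. Fix
$N\ge 2s/\eps$ and a prime $p>(2k)^{4N}$, define $A$ and $B$ as in \S5, and let
$X=p^H$ with $H\ge B$. Insert coefficients with $\sum|a_x|^2=1$ into the
definition of $\grf_c(\zeta)$. Each $S_c$ now has integral $1$, and Lemmata
\ref{lemma3.1}, \ref{lemma3.2}, \ref{lemma4.1} and \ref{lemma5.1} hold with the
same proofs. The substitution in Lemma \ref{lemma2.1} gives
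\[
\oint|\grf_c(\zeta)|^{2s}\dal\le D(X/p^c)
\Bigl(\sum_{x\equiv\zeta\mmod{p^c}}|a_x|^2\Bigr)^s\quad(0\le c\le H).
\]
In the proof of Lemma \ref{lemma5.2} we replace H\"older's inequality by
Minkowski's. Together with \eqref{4.2}, this gives
\[
\int_\grB S_b^s(1+R_b)\dal
\le\biggl(\sum_{\eta=1}^{p^b}
\Bigl(\int_\grB|\grf_b(\eta)|^{2s}(1+R_b)\dal\Bigr)^{1/s}\biggr)^s
\le p^{4k}D(X/p^b).
\]
It follows from \eqref{4.1} and Lemma \ref{lemma5.1} that
\[
D(X)\le(2k)^{2s}D(X/p)+p^{4k}\sum_{b=A}^Bp^{sb/N}D(X/p^b).
\]
Our choice of $p$ ensures that $(2k)^{2s}p^{-2s/N}\le\frac12$. In view of
\eqref{5.2} and the trivial bound for $H<B$, induction on $H$ shows that
$D(p^H)\le p^{sB+2sH/N}$ for all $H\ge 0$. Hence $D(X)\ll X^\eps$ for all
$X\ge 1$.
\end{proof}

\end{document}
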